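\documentclass[12pt]{amsart}

\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\Abb}{\mathbb{A}}
\newcommand{\Cbb}{\mathbb{C}}
\newcommand{\Gbb}{\mathbb{G}}
\newcommand{\Pbb}{\mathbb{P}}
\newcommand{\Qbb}{\mathbb{Q}}
\newcommand{\Zbb}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\Qbb}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Jcal}{\mathcal{J}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\pbf}{\mathbf{p}}
\newcommand{\qbf}{\mathbf{q}}
\newcommand{\Frm}{\mathrm{F}}
\newcommand{\Wrm}{\mathrm{W}}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\Gr}{\operatorname{Gr}^{\Wrm}}
\newcommand{\Hom}{\operatorname{Hom}}
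\newcommand{\End}{\operatorname{End}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\smin}{\smallsetminus}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{theorem*}{Theorem}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\numberwithin{equation}{section}

\title{A Torelli theorem for Zariski neighbourhoods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every point of a smooth complex variety of dimension at least two has a basis of Zariski neighbourhoods which are determined over $\Cbb$, among all smooth varieties of that dimension, by their rational cohomology ring and its mixed Hodge structure. This is a finite-rank, biregular form of Topaz's Torelli theorem for function fields. A complex curve has arbitrarily small open subsets of this kind exactly when its genus is at least two.
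\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The model for recovering a variety from its cohomology is the theorem of Torelli.

\begin{theorem*}
Two compact Riemann surfaces are isomorphic as soon as their first integral cohomology groups are isomorphic as polarized Hodge structures.
\end{theorem*}

Topaz~\cite{Topaz} found a birational analogue which holds in every dimension $\geq 2$ and needs only rational coefficients. It differs from the classical theorem in three ways. Its input has infinite rank, since it involves all open subsets of the variety at once. Its output is a function field and not a variety. Finally, this field is recovered only as an abstract field, without its complex structure. We prove a theorem which removes all three differences: the cohomology of a \emph{single} well-chosen open subset determines that subset \emph{as a complex variety}.

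\subsection{Main results}

Let $k \subset \Cbb$ be an algebraically closed field. Varieties are integral, separated and of finite type. The cohomology of a $k$-variety $U$ is the singular cohomology of $U(\Cbb)$, and $\Wrm$ denotes its weight filtration. Call a smooth complex variety $U$ a \emph{Torelli variety} if every smooth complex variety $V$ of the same dimension, with $\HH^*(V,\Qbb) \cong \HH^*(U,\Qbb)$ as graded rings with mixed Hodge structure, is isomorphic to $U$ over $\Cbb$. Our main result, spelled out in Theorem~\ref{theorem:main}, is the following.

\begin{maintheorem}\label{main:A}
Let $X$ be a smooth $k$-variety of dimension $d \geq 2$. Every point of $X$ has a basis of affine open neighbourhoods $U$ such that $U_\Cbb$ is determined up to $\Cbb$-isomorphism, among all smooth complex varieties of dimension $d$, by:
\begin{enumerate}
\item The graded $\Cbb$-algebra $\HH^*(U,\Cbb)$.
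\item The pure Hodge structure $\Gr_3 \HH^2(U,\Qbb)$.
\end{enumerate}
In particular, $U_\Cbb$ is a Torelli variety. If $k = \Qbar$, then \textup{(1)} alone determines $U$ up to Galois conjugation.
\end{maintheorem}

No lattice or polarization is used, and no compatibility between (1) and (2) is required. The competing variety is not assumed to be affine, or defined over $k$.

For a function field $K|k$ and a ring $\Lambda$, let $\HH^n(K|k,\Lambda)$ be the colimit of $\HH^n(U,\Lambda)$ over the nonempty open subsets $U$ of a model. Let $\Rcal(K|k,\Lambda)$ be the set of pairs of classes of degree one whose product is zero. The main theorem of~\cite{Topaz} says that, for $\Lambda \subset \Qbb$ and $\trdeg(K|k) \geq 2$, the mixed Hodge structure $\HH^1(K|k,\Lambda)$ and the set $\Rcal(K|k,\Lambda)$ determine $K|k$ as an extension of fields. The first part of our argument, applied at the generic point, gives a statement which contains that theorem. We write $\kappa$ for the Kummer map.

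\begin{maintheorem}\label{main:B}
Let $K|k$ and $L|l$ be function fields over algebraically closed subfields of $\Cbb$, with $\trdeg(K|k) \geq 2$, and let $\Lambda$ be any subring of $\Cbb$. Let $\phi : \HH^1(K|k,\Lambda) \to \HH^1(L|l,\Lambda)$ be a $\Lambda$-linear map with
\[ (\phi \times \phi)^{-1} \Rcal(L|l,\Lambda) = \Rcal(K|k,\Lambda). \]
Then there are a unique field embedding $\rho : K \to L$ and a unique $\lambda \in \Cbb^\times$ such that $\lambda \cdot \phi\kappa(g) = \kappa(\rho g)$ for all $g \in K^\times$. One has $\rho^{-1}(l) = k$, and $\rho$ is bijective if $\phi$ is.
\end{maintheorem}

Dimension one is excluded in~\cite{Topaz}. We treat it in the appendix, which completes the picture over $\Cbb$.

\begin{maintheorem}\label{main:C}
Let $X$ be a smooth complex variety of positive dimension. Every nonempty open subset of $X$ contains an open Torelli subvariety if and only if $X$ is not a curve of genus $0$ or $1$.
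\end{maintheorem}

The restrictions in Theorem~\ref{main:A} are needed. The dimension must be fixed because of $U \times \Abb^1$. The last assertion fails for every $U$ which cannot be defined over $\Qbar$, since specialization produces a homeomorphic variety which can~\cite[Corollaire 5.1]{Verdier}. One also cannot replace (2) by the Hodge structure on $\HH^1$. Indeed, if $U$ is open in a very general quintic surface, then $\HH^1(U,\Qbb)$ is a sum of copies of $\Qbb(-1)$, and all conjugates of $U$ under $\operatorname{Aut}(\Cbb)$ have the same complex cohomology algebra, although they are not all birational. The function fields of these conjugates also show that the data of~\cite{Topaz} do not determine $K$ over $\Cbb$.

\subsection{Earlier work}

Besides~\cite{Topaz}, function fields have been reconstructed from Milnor K-theory by Bogomolov--Tschinkel~\cite{BT09} and Cadoret--Pirutka~\cite{CP}. Recent preprints of OpenAI~\cite{OAI1,OAI2} prove the pro-$\ell$ and mod-$\ell$ forms of the Bogomolov--Pop conjecture, from which it follows that the integral ring $\HH^*(K|k,\Zbb)$ determines $K|k$. These results all use invariants of infinite rank and produce abstract field isomorphisms.

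The shape of Theorem~\ref{main:A} is that of Grothendieck's prediction on anabelian neighbourhoods, proved by Schmidt--Stix~\cite{SS}. There the invariant is the arithmetic fundamental group over a finitely generated field. See~\cite{Wang} for a Hodge-theoretic approach to anabelian geometry, again through fundamental groups. Over $\Qbar$, the idea of rigidifying a divisor by enlarging it appears in work of Paranjape~\cite{Paranjape}.

\subsection{About the proof}

Suppose that $V$ has the cohomology of $U$. We proceed in three steps.
\begin{enumerate}
\item Relations among classes of degree one produce functions on $V$, and then a morphism from $V$ to a specialization of $U$ (\S\S\ref{section:pentagons}--\ref{section:anab}). The underlying calculation is a form of the rigidity of Bol's web~\cite{Bol}; compare~\cite{Pereira}. Related calculations with derivations are due to Rovinsky (see~\cite[Proposition 9]{BT12}) and occur in~\cite{CP,OAI3}. We propagate it by ruler constructions in the manner of von Staudt.
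\item We encode the constants of $U$ as $j$-invariants of elliptic curves, and make these curves occur in $\Gr_3\HH^2(U,\Qbb)$ with very large multiplicity. This forces the specialization to be $U_\Cbb$ itself (\S\ref{section:elliptic}). Unwanted elliptic curves are controlled by the specialization method of Serre and Noot.
\item A count of Betti numbers shows that the morphism is an isomorphism (\S\ref{section:betti}).
\end{enumerate}
The steps interfere with one another, since each divisor removed for one of them changes the cohomology seen by the others. We therefore make all three quantitative and balance them in \S\ref{section:proof}. None of the reconstruction theorems for function fields mentioned above is used.

\section{Cohomology}\label{section:cohom}

\subsection{The Deligne splitting}

We use the following standard facts; see~\cite{HodgeII,HodgeIII} and~\cite[Chapters 3--5]{PS}.

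\begin{fact}\label{fact:hodge}
Let $V$ be a smooth complex variety.
\begin{enumerate}
\item There is a decomposition $\HH^n(V,\Cbb) = \bigoplus I^{p,q}$, with $p,q \leq n \leq p+q$, which splits the Hodge and weight filtrations and is compatible with pullbacks and cup products. For $n = 1$, complex conjugation exchanges $I^{1,0}$ with $I^{0,1}$ and preserves $I^{1,1}$.
\item $\Frm^n\HH^n(V,\Cbb)$ is the space of logarithmic $n$-forms on any normal crossings compactification of $V$. These forms are closed, and their cup product is the wedge product.
\end{enumerate}
\end{fact}

We normalize (2) by $(2\pi i)^n$, so that the Kummer class $\kappa(g) \in \HH^1(V,\Zbb)$ of a unit $g$ is the form $\dlog g$. It lies in $I^{1,1}$. If $u$ and $1+u$ are units, then
\begin{equation}\label{equation:steinberg}
\kappa(u) \cup \kappa(1+u) = 0,
\end{equation}
because this product is pulled back from an affine curve.

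\begin{lemma}\label{lemma:kernel}
Let $f : V \to U$ be a dominant morphism of smooth complex varieties. The kernel of $f^*$ on $\HH^n(U,\Qbb)$ lies in $\Wrm_{2n-2}$. In particular, $f^*$ is injective on $\Gr_3\HH^2$.
\end{lemma}
\begin{proof}
Pullback of forms is injective, so the kernel is a mixed Hodge substructure with $\Frm^n = 0$. It therefore has no Hodge type $(n,q)$, and by symmetry no type $(p,n)$.
\end{proof}

\subsection{Function fields}

For a function field $L|\Cbb$, we abbreviate $\HH^n(L) := \HH^n(L|\Cbb,\Cbb)$. Fact~\ref{fact:hodge} passes to this colimit, and we write $\alpha^{p,q}$ for the components of a class $\alpha$. The subspace $I^{1,0} \oplus I^{0,1}$ of $\HH^1(L)$ is the first cohomology of a smooth projective model, so it has finite dimension. If $V$ is a smooth model of $L$, then $\HH^1(V,\Cbb)$ and $\Frm^n\HH^n(V,\Cbb)$ inject into $\HH^*(L)$. By taking residues, one sees that $g \in L^\times$ is a unit on $V$ whenever $\kappa(g) \in \HH^1(V,\Cbb)$.

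Functions will be called \emph{independent} if they are algebraically independent over the constants, that is, if the wedge product of their differentials is nonzero.

\begin{lemma}\label{lemma:forms}
Let $\alpha,\beta \in \HH^1(L)$.
\begin{enumerate}
\item If $\alpha \cup \beta = 0$, then $(\alpha^{1,1} + c\alpha^{1,0}) \wedge (\beta^{1,1} + c\beta^{1,0}) = 0$ for all $c \in \Cbb$.
\item If $\alpha \cup \kappa(u_1) = \alpha \cup \kappa(u_2) = 0$ with $u_1,u_2$ independent, then $\alpha = 0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The coefficients of $1,c,c^2$ in (1) are the components of $\alpha \cup \beta$ of types $(2,2)$, $(2,1)$, $(2,0)$. In (2), it follows that $\alpha^{1,1}$ and $\alpha^{1,0}$ are proportional to both $du_1$ and $du_2$, so they vanish. The same applies to $\overline\alpha$, since Kummer classes are real.
\end{proof}

\section{Pentagons}\label{section:pentagons}

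In this section $L|\Cbb$ is a function field. A \emph{pentagon} in a graded-commutative algebra is a tuple $(a,a',b,b',e)$ of elements of degree one satisfying
\[ a \cdot a' = b \cdot b' = (a-e)\cdot(b-e) = (a'-e)\cdot(b'-e) = 0. \]
By~\eqref{equation:steinberg}, two independent functions $x,y$ give a pentagon
\[ \pbf(x,y) := \big(\kappa(x),\ \kappa(x-1),\ \kappa(y),\ \kappa(y-1),\ \kappa(x-y)\big) \]
in the cohomology of any smooth model on which the five functions are units. A pentagon $\qbf$ of forms or of classes is \emph{standard} if $\lambda \qbf = \pbf(\xi,\eta)$ for some $\lambda \in \Cbb^\times$ and independent $\xi,\eta \in L$. In that case the first two entries of $\qbf$ determine $\xi$ and $\lambda$, through the equalities of forms
\begin{equation}\label{equation:ratio}
\xi a = (\xi - 1)a', \qquad \lambda a = \dlog \xi.
\end{equation}

\subsection{Pentagons of forms}

\begin{lemma}\label{lemma:bol}
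Let $(a,a',b,b',e)$ be a pentagon of closed forms in $\Omega^1_{L|\Cbb}$ which are linearly independent over $\Cbb$, with $a \wedge b \neq 0$. Then it is standard.
\end{lemma}
\begin{proof}
The ratios $a/a'$ and $b/b'$ are nonconstant elements of $L$. Write them as $1 - 1/\xi$ and $1 - 1/\eta$, with $\xi,\eta \in L \smin \Cbb$. The last two relations give $r,r' \in L$ with
\[ e = ra + (1-r)b = r'a' + (1-r')b'. \]
Comparing coefficients gives $r(1-1/\xi) + (1-r)(1-1/\eta) = 1$, that is, $r(\xi-\eta) = \xi$.

Since $a$ and $a'$ are closed, $d\xi \wedge a = 0$. Likewise $d\eta \wedge b = 0$ and $dr \wedge (a-b) = 0$. As $\eta/\xi = 1 - 1/r$, there are $\lambda_1,\lambda_2,\lambda_3 \in L$ with
\[ \dlog \xi = \lambda_1 a, \qquad \dlog \eta = \lambda_2 b, \qquad \dlog(\xi/\eta) = \lambda_3(a-b). \]
The $\lambda_i$ are thus equal to a single $\lambda \neq 0$. Differentiating gives $d\lambda \wedge a = d\lambda \wedge b = 0$, so $\lambda$ is constant. Substituting, we find $\lambda a' = \dlog(\xi-1)$, $\lambda b' = \dlog(\eta-1)$ and $\lambda e = \dlog(\xi-\eta)$.
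\end{proof}

\subsection{Pentagons of classes}

Call a pentagon in $\HH^*(L)$ \emph{nondegenerate} if its five $(1,1)$-components are linearly independent and $a^{1,1} \cup b^{1,1} \neq 0$. Every $\pbf(x,y)$ is nondegenerate.

\begin{lemma}\label{lemma:nondegenerate}
A nondegenerate pentagon $\qbf$ is standard.
\end{lemma}
\begin{proof}
By Lemma~\ref{lemma:forms}, $\qbf^{1,1} + c\,\qbf^{1,0}$ is a pentagon of closed forms. It satisfies the hypotheses of Lemma~\ref{lemma:bol} for all small $c$. Its entries are then multiples of Kummer classes, so they lie in $I^{1,1}$, and hence $\qbf^{1,0} = 0$. The conjugate of $\qbf$ is also a nondegenerate pentagon, so $\qbf^{0,1} = 0$. Now take $c = 0$.
\end{proof}

The next proposition recognizes Kummer classes without any hypothesis on Hodge structures.

\begin{proposition}\label{proposition:standard}
Let $U,V$ be smooth complex varieties. Let $\phi : \HH^1(U,\Cbb) \to \HH^1(V,\Cbb)$ be a linear isomorphism such that $\alpha \cup \beta = 0$ if and only if $\phi\alpha \cup \phi\beta = 0$. Let $x,y$ be independent functions such that $x$, $x-1$, $y$, $y-1$, $x-y$ are units on $U$. Then $\phi\pbf(x,y)$ is standard.
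\end{proposition}
\begin{proof}
Put $\qbf := \phi\pbf(x,y)$. For $c \in \Cbb^\times$, let $\theta_c$ be the algebra automorphism of $\HH^*(V,\Cbb)$ which acts on $I^{p,q}$ by $c^{p+2q}$. Then $\pbf_c := \phi^{-1}\theta_c\qbf$ is a pentagon in $\HH^*(U,\Cbb)$. It is nondegenerate for $c = 1$, hence for all $c$ in a disc around $1$. By Lemma~\ref{lemma:nondegenerate}, for these $c$ the line $\Cbb\pbf_c \subset \HH^1(U,\Cbb)^5$ is spanned by a rational vector. There are only countably many such lines, so by continuity this line does not depend on $c$.

Thus $\qbf$ is an eigenvector of all these $\theta_c$, and its five entries lie in one and the same of the spaces $I^{1,0}$, $I^{0,1}$, $I^{1,1}$. So $\qbf$ or $\overline\qbf$ consists of logarithmic forms. They are linearly independent, and the first two have nonzero product by the hypothesis on $\phi$. Lemma~\ref{lemma:bol} shows that $\qbf$ or $\overline\qbf$ is standard. The conjugate of a standard pentagon is standard, as Kummer classes are real.
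\end{proof}

\section{An anabelian result of finite type}\label{section:anab}

Let $X$ be a $k$-variety with function field $K$, and let $P$ be a point of $X$, not necessarily closed. A \emph{frame at $P$} is a family $t = (t_i)_{i \in I}$ in $\Ocal_{X,P}$, with $1,2 \in I$, such that for every $i \neq 1$:
\begin{enumerate}
\item The functions $t_1,t_i$ are independent.
\item The elements $1,t_1(P),t_i(P)$ of the residue field are linearly independent over $\Qbb$.
\end{enumerate}
Fix a frame and put $x := t_1$, $y := t_2$. For $F$ in the polynomial ring $\Qbb[T] = \Qbb[T_i : i \in I]$, write $F(P)$ for the value of $F(t)$ at $P$. Independence of quotients of polynomials always refers to their values at $t$.

\subsection{Constructions}

A \emph{construction} is a finite set $\Sigma \subset \Qbb[T]$ of polynomials not vanishing at $P$, which can be ordered so that each member $H$ satisfies one of the following:
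\begin{enumerate}
\item[(a)] $H$ is a constant, or some $T_i$, or some $T_i - 1$.
\item[(b)] $H$ is a product of two earlier members.
\item[(c)] $H = F_1 + G_1 = F_2 + G_2$ for earlier members $F_\nu,G_\nu$ such that $F_1/H$ and $F_2/H$ are independent.
\end{enumerate}
A finite union of constructions is a construction. A polynomial is \emph{accessible} if it belongs to some construction. Below, ``general'' means outside a proper Zariski closed subset.

\begin{lemma}\label{lemma:moving}
Suppose that $H(P) \neq 0$, and let $F_a \in \Qbb[T]$ depend polynomially on $a \in \Qbb^m$. Assume that $F_a$ and $H - F_a$ are accessible for general $a$, and that the functions $F_a(t)/H(t)$ generate a field of transcendence degree $\geq 2$ over $k$. Then $H$ is accessible.
\end{lemma}
\begin{proof}
The form $d(F_a/H) \wedge d(F_{a'}/H) \in \Omega^2_{K|k}$ is a nonzero polynomial in $(a,a')$. Apply (c) with a general pair.
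\end{proof}

\begin{proposition}\label{proposition:accessible}
Every $H \in \Qbb[T]$ with $H(P) \neq 0$ is accessible.
\end{proposition}
\begin{proof}
For $i \neq 1$, let $\Lcal_i$ be the $\Qbb$-span of $1,T_1,T_i$. Its nonzero elements do not vanish at $P$. The four points $T_1$, $T_1-1$, $T_i$, $T_i-1$ of the projective plane $\Pbb(\Lcal_i)$ are in general position. By the classical theorem on M\"obius nets, every rational point of this plane is obtained from them by repeatedly intersecting two distinct lines, each joining two earlier points. A new point $H$ obtained in this way has the form $F_1+G_1 = F_2+G_2$, where the summands represent earlier points and $H,F_1,F_2$ is a basis of $\Lcal_i$. Then $F_1/H$ and $F_2/H$ generate $k(x,t_i)$, so (c) applies. Thus all nonzero elements of $\Lcal_i$ are accessible.

Put $\Lcal := \Lcal_2$. Let $\Gcal$ be the set of $G \in \Qbb[T]$ such that $G + \ell$ is accessible for general $\ell \in \Lcal$. It contains $\Lcal$ and is stable under scalars. We apply Lemma~\ref{lemma:moving} four times. In the last three applications $\ell \in \Lcal$ is general, so that $H(P) \neq 0$.

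\emph{Any $H \in \Gcal$ with $H(P) \neq 0$ is accessible.} Use the family $-\ell'$, with $\ell' \in \Lcal$. The field generated contains $x$ and $y$.

\emph{One has $T_i \in \Gcal$.} We may assume $i \neq 1$. For $H = T_i + \ell$, use the family $T_i + a_1T_1 + a_2$. The field generated contains $x$ and $t_i$.

\emph{If $G,G' \in \Gcal$, then $G + G' \in \Gcal$.} For $H = G+G'+\ell$, use the family $G + \ell'$, with $\ell' \in \Lcal$. The field generated contains $x$ and $y$.

\emph{If $G \in \Gcal$, then $T_iG \in \Gcal$.} For $H = T_iG + \ell$, use $F_a = (T_i+a_1)(G+a_2)$. Both factors, as well as
\[ H - F_a = \ell - a_1G - a_2T_i - a_1a_2, \]
lie in $\Gcal$ and do not vanish at $P$ for general $a$, so they are accessible. The field generated contains $1/H$, $t_i/H$ and $G/H$. It therefore contains $t_i$ and $\ell(t)$, which are independent for general $\ell$.

Hence $\Gcal = \Qbb[T]$, and the first of the four assertions concludes the proof.
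\end{proof}

\subsection{The cost of a construction}

\begin{proposition}\label{proposition:cost}
Let $F_m \in \Qbb[T]$ depend polynomially on $m$, and assume that $F_m(P)$ is not identically zero. There are positive integers $m_0,c$ such that, for every $N \geq m_0$, the polynomials $F_m$ for integers $m_0 \leq m \leq N$ lie in a construction with at most $cN$ members, all of degree at most $c$.
\end{proposition}
\begin{proof}
We use induction on the degree in $m$. Degree zero is Proposition~\ref{proposition:accessible}. Put $\Delta_m := F_{m+1} - F_m$ and take $\ell_1,\ell_2,\ell_3 \in \Lcal$. For $\{i,j,j'\} = \{1,2,3\}$, consider
\begin{align*}
F_{m+1} + \ell_i &= (F_m + \ell_j) + (\Delta_m + \ell_i - \ell_j) = (F_m + \ell_{j'}) + (\Delta_m + \ell_i - \ell_{j'}), \\
F_m &= -\ell_1 + (F_m + \ell_1) = -\ell_2 + (F_m + \ell_2).
\end{align*}
The value at $P$ of each term is a nonzero polynomial in $(m,\ell_1,\ell_2,\ell_3)$. Two quotients $F/H$ and $F'/H$ are independent exactly when the trilinear expression
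\[ \omega(H,F,F') := H\,dF \wedge dF' + F\,dF' \wedge dH + F'\,dH \wedge dF \in \Omega^2_{K|k} \]
is nonzero. For the first line this expression is a polynomial in $(m,\ell_1,\ell_2,\ell_3)$. It is nonzero because its part of degree three in the $\ell$'s is $\omega(\ell_i,\ell_j,\ell_{j'})$. For the second line it is $\omega(F_m,\ell_1,\ell_2)$, which is a nonzero polynomial because the quotients $\ell/F_m$ generate a field containing $x$ and $y$.

So we can fix $\ell_1,\ell_2,\ell_3$ such that both lines are instances of (c) for all large $m$. Apply the inductive hypothesis to the six families $\Delta_m + \ell_i - \ell_j$, and take $m_0$ large. Apply Proposition~\ref{proposition:accessible} to the $-\ell_i$ and the $F_{m_0} + \ell_i$. Each value of $m$ then adds four more members.
\end{proof}

\subsection{Transporting constructions}

Let $L|\Cbb$ be a function field, and let $\Theta \subset K^\times$ be a subgroup containing $k^\times$. Call a homomorphism $\chi : \Theta/k^\times \to \HH^1(L)$ \emph{admissible} if:
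\begin{enumerate}
\item $\chi(u) \cup \chi(1+u) = 0$ whenever $u, 1+u \in \Theta$.
\item $\chi(u) \cup \chi(v) \neq 0$ whenever $u,v \in \Theta$ are independent and $\chi(u),\chi(v) \in \kappa(L^\times)$.
\end{enumerate}

\begin{proposition}\label{proposition:transport}
Let $\Sigma$ be a construction, and suppose that $\Theta$ contains all $t_i$, all $t_i - 1$, and all $H(t)$ with $H \in \Sigma$. Let $\chi$ be admissible, and let $\tau_i \in L \smin \Cbb$ satisfy $\chi(t_i) = \kappa(\tau_i)$ and $\chi(t_i-1) = \kappa(\tau_i-1)$. Then:
\begin{enumerate}
\item For all $H \in \Sigma$, one has $H(\tau) \neq 0$ and $\chi(H(t)) = \kappa(H(\tau))$.
\item If $R \in \Qbb[T]$ satisfies $R(t) = 0$, and $T_1+R$ and $T_1+R-1$ lie in $\Sigma$, then $R(\tau) = 0$.
\end{enumerate}
\end{proposition}
\begin{proof}
We prove (1) along the ordering of $\Sigma$. Only rule (c) needs an argument. Put $u_\nu := F_\nu(\tau)/G_\nu(\tau)$ for $\nu = 1,2$. The two functions $F_\nu(t)/G_\nu(t)$ are independent, so admissibility gives $\kappa(u_1) \cup \kappa(u_2) \neq 0$. Hence $u_1,u_2$ are independent, and $H(\tau) = G_1(\tau)(1+u_1) \neq 0$. By admissibility and by~\eqref{equation:steinberg}, both
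\[ \chi(H(t)) - \kappa(G_\nu(\tau)) \quad \text{and} \quad \kappa(H(\tau)) - \kappa(G_\nu(\tau)) \]
have zero product with $\kappa(u_\nu)$. Their difference does not depend on $\nu$, so it vanishes by Lemma~\ref{lemma:forms}(2).

In (2), part (1) gives $\kappa(\tau_1 + R(\tau)) = \kappa(\tau_1)$ and $\kappa(\tau_1 - 1 + R(\tau)) = \kappa(\tau_1-1)$. Thus $R(\tau)$ lies in $\Cbb\tau_1 \cap \Cbb(\tau_1-1) = 0$.
\end{proof}

\section{Betti numbers}\label{section:betti}

In this section and the next we work over $\Cbb$, and cohomology has rational coefficients. We will use that closed subsets of $\Abb^r$ of pure dimension and bounded degree have bounded Betti numbers, with or without compact supports. The same holds for differences of two such sets. This follows from the constructibility of direct images, since these sets form finitely many algebraic families.

\begin{proposition}\label{proposition:betti}
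Given $r$ and $\delta$, there is a constant $c$ with the following property. Let $X \subset \Abb^r$ be a smooth closed subvariety of dimension $d \geq 2$ and degree $\leq \delta$. Let $U \neq \emptyset$ be the complement in $X$ of at most $Q$ hypersurfaces of degree $\leq \delta$, where $Q \geq 1$. Assume that each coordinate function omits at least $M \geq 2$ values on $U$, and that
\[ (M-1)^{d-1} > c\,Q^{d-2}. \]
If $V$ is a smooth variety of dimension $d$ with the same Betti numbers as $U$, then every dominant morphism $f : V \to U$ is an isomorphism.
\end{proposition}

The difficulty is that $f^*$ need not be injective a priori. We show that its kernel is small, whereas a failure of $f$ to be an isomorphism over a divisor would produce a lot of cohomology.

\subsection{An upper bound}

\begin{lemma}\label{lemma:upper}
For $U$ as above, $\sum_n \dim \Wrm_{2n-2}\HH^n(U) \leq c'\,Q^{d-2}$, where $c'$ depends only on $r$ and $\delta$.
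\end{lemma}
\begin{proof}
For an algebraic set $Y$ of pure dimension $e$, put
\[ \nu(Y) := \sum_j \dim \big( \HH^j_c(Y)/\Wrm_{2(j-e)+1} \big). \]
By Poincar\'e duality, the sum in the statement is $\nu(U)$. If $Z \subset Y$ is closed of pure dimension $e-1$, the exact sequence $\HH^{j-1}_c(Z) \to \HH^j_c(Y \smin Z) \to \HH^j_c(Y)$ gives $\nu(Y \smin Z) \leq \nu(Y) + \nu(Z)$. If $Y$ is affine and $e = 1$, then $\nu(Y) = 0$, because $\HH^0_c(Y) = 0$ and $\HH^j_c(Y)$ has weights $\leq j$.

Let $Y \subset \Abb^r$ be closed, of pure dimension $e \geq 2$ and bounded degree, and let $H_1,H_2,\ldots$ be at most $Q$ hypersurfaces of degree $\leq \delta$. We show by induction on $e$ that $\nu(Y \smin \bigcup H_i) = O(Q^{e-2})$. Discard the components of $Y$ which lie in some $H_i$. Each $Y \cap H_i$ is then empty, or of pure dimension $e-1$ and bounded degree. Removing the $H_i$ one at a time gives
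\[ \nu\Big(Y \smin \bigcup_i H_i\Big) \leq \nu(Y) + \sum_i \nu\Big((Y \cap H_i) \smin \bigcup_{i' < i} H_{i'}\Big). \]
The term $\nu(Y)$ is bounded. Each other term is zero if $e = 2$, and is $O(Q^{e-3})$ if $e \geq 3$.
\end{proof}

\subsection{A lower bound}

By the support of a complex of sheaves we mean the set of points where its stalk has nonzero cohomology.

\begin{lemma}\label{lemma:lower}
Let each of $B_1,\ldots,B_r$ be the complement in $\Abb^1$ of a finite set of at least $M \geq 2$ points. Let $\Ccal$ be a bounded constructible complex of $\Qbb$-sheaves on $\prod B_i$. If the supports of $\Ccal$ and of $\Hcal^q(\Ccal)$ both have dimension $e \geq 0$, then
\[ \dim \HH^{q+e}_c\Big(\prod B_i,\Ccal\Big) \geq (M-1)^e. \]
\end{lemma}
\begin{proof}
This is clear for $e = 0$. For $e \geq 1$, choose a projection $p$, to a factor $B$, which is nonconstant on an $e$-dimensional component of the support of $\Hcal^q(\Ccal)$. The restriction of $\Ccal$ to a general fibre of $p$ satisfies the hypothesis with $e-1$. By induction and base change, $\Fcal := R^{q+e-1}p_!\Ccal$ has generic rank $n \geq (M-1)^{e-1}$.

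The Leray spectral sequence lives in columns $0,1,2$, so $\HH^1_c(B,\Fcal)$ is a subquotient of the group in the statement. Dividing $\Fcal$ by its sections with finite support does not change $\HH^1_c$, and afterwards all stalks have dimension $\leq n$. The Euler characteristic with compact supports is then at most $n(1-M)$. Hence $\dim \HH^1_c(B,\Fcal) \geq n(M-1)$.
\end{proof}

\subsection{Proof of Proposition~\ref{proposition:betti}}

Take $c := 2c'$. Since $U$ and $V$ are smooth of the same dimension, there is a trace map $Rf_!\Qbb_V \to \Qbb_U$, which induces the transpose of $f^*$ on cohomology with compact supports. Let $\Ccal$ be its cone. The kernel and cokernel of $f^*$ have the same dimension. Hence Lemmas~\ref{lemma:kernel} and~\ref{lemma:upper} give
\[ \dim \HH^*_c(U,\Ccal) = 2\dim\ker f^* \leq c\,Q^{d-2} < (M-1)^{d-1}. \]
The variety $U$ is locally closed in a product as in Lemma~\ref{lemma:lower}. Applying that lemma to the extension of $\Ccal$ by zero, we see that the closure $Z \subset U$ of the support of $\Ccal$ has codimension $\geq 2$.

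A fibre of $f$ over $U \smin Z$ has the compactly supported cohomology of a point, so it is a point. By Zariski's main theorem, $f$ restricts to an isomorphism $V^\circ := f^{-1}(U \smin Z) \cong U \smin Z$. For $i \leq 2$, the composite $\HH^i(U) \to \HH^i(V) \to \HH^i(V^\circ)$ is therefore bijective. As the Betti numbers agree, so is the second arrow. It follows that $\HH^2_{V \smin V^\circ}(V) = 0$, which means that $V \smin V^\circ$ contains no divisor. The Jacobian determinant of $f$ thus has no zeros. So $f$ is \'etale and birational, hence an open immersion.

Suppose that $Z' := U \smin V$ is nonempty, of dimension $e \leq d-2$. Lemma~\ref{lemma:lower} gives $\HH^e_c(Z') \neq 0$. But $U$ is smooth and affine, so $\HH^j_c(U) = 0$ for $j < d$, and the same holds for $V$ by the equality of Betti numbers. This contradicts the exactness of $\HH^e_c(U) \to \HH^e_c(Z') \to \HH^{e+1}_c(V)$. \qed

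\section{Elliptic curves in the boundary}\label{section:elliptic}

\subsection{Multiplicities}

For a smooth variety $V$ and an elliptic curve $E$, put
\[ \mu(V,E) := \dim_\Qbb \Hom\big(\HH^1(E)(-1),\ \Gr_3\HH^2(V)\big), \]
where $\Hom$ refers to morphisms of Hodge structures. Say that a divisor \emph{involves $E$} if one of its components has a nonconstant rational map to $E$.

\begin{lemma}\label{lemma:multiplicity}
Let $X \subset \Abb^r$ be a smooth closed subvariety. Let $U \neq \emptyset$ be the complement in $X$ of finitely many hypersurfaces $H_i$ of degree $\leq \delta$, and let $Q_E$ be the number of $i$ for which $X \cap H_i$ involves $E$.
\begin{enumerate}
\item One has $\mu(U,E) \leq c\,(Q_E+1)$, where $c$ depends only on $X$ and $\delta$.
\item If $X = \Abb^2$ and the $H_i$ are distinct irreducible curves, then $\mu(U,E) \geq Q_E$.
\end{enumerate}
\end{lemma}
\begin{proof}
Removing from $X$ the singular locus of $X \smin U$ changes neither $\HH^2(X)$ nor $\Gr_3\HH^3(X)$. The Gysin sequence then gives an exact sequence of polarizable Hodge structures
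\[ 0 \to \Gr_3\HH^2(X) \to \Gr_3\HH^2(U) \to \bigoplus_D \HH^1(\widetilde D)(-1) \to \Gr_3\HH^3(X). \]
Here $D$ runs over the components of $X \smin U$, and $\widetilde D$ is a smooth projective model of $D$. Only those $D$ which involve $E$ admit a nonzero morphism $\HH^1(E) \to \HH^1(\widetilde D)$, and all of them do. This proves (2). The same sequence for $X \smin H_i$ bounds the sum of the $b_1(\widetilde D)$ over $D \subset H_i$ by $b_2(X \smin H_i) + b_3(X)$, which proves (1).
\end{proof}

\subsection{Specialization}

The following is the specialization theorem of Serre and Noot~\cite{Noot}, combined with the quantitative form of Hilbert's irreducibility theorem. We recall the argument.

\begin{fact}\label{fact:specialization}
Let $\Acal$ be an abelian scheme over a nonempty open subset $Y \subset \Abb^r_\Cbb$, with geometric generic fibre $\Acal_{\overline\eta}$. All but $o(N^r)$ points $a \in \{1,\ldots,N\}^r$ lie in $Y$ and have the property that specialization $\End(\Acal_{\overline\eta}) \otimes \Qbb \to \End(\Acal_a) \otimes \Qbb$ is bijective.
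\end{fact}
\begin{proof}
Descend $\Acal \to Y$ to a finitely generated field $F$, and let $G$ be the image of $\pi_1(Y_F)$ acting on an $\ell$-adic Tate module. The Frattini subgroup of $G$ is open~\cite[\S10.6]{Serre}. Let $Y' \to Y_F$ be the corresponding Galois cover. If its fibre over $a \in Y(F)$ is connected, then the Galois group of $F$, acting through $a$, has image $G$. By Faltings' theorem over finitely generated fields~\cite[Chapter VI]{FW}, both geometric endomorphism algebras, tensored with $\Qbb_\ell$, are then the commutant of $\Lie G$.

Let $u$ be a transcendence basis of $F$, and let $Z$ denote the coordinates on $\Abb^r$. The function field of $Y'$ is defined over $\Qbb(u,Z)$ by an irreducible polynomial $h(u,Z,W)$ with rational coefficients. For $a \in \Zbb^r$ outside a proper closed subset, the fibre over $a$ is connected whenever $h(u,a,W)$ is irreducible over $\Qbb$. This fails for only $o(N^r)$ of our points; see~\cite{Cohen} or~\cite[Chapters 9 and 13]{Serre}.
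\end{proof}

\subsection{A family of divisors}\label{subsection:family}

Let $X$ be a smooth affine $k$-variety of dimension $d \geq 2$, and let $P \in X(k)$. Choose a smooth projective compactification $\overline X$, and a smooth irreducible surface $S \subset \overline X$ cut out by $d-2$ hyperplanes. Choose linear forms $h_0,h_1,h_2$ with no common zero on $S \cup \{P\}$. They define a finite morphism $\pi : S \to \Pbb^2$. Put $x := h_1/h_0$ and $y := h_2/h_0$, and let $C_0 \subset \Pbb^2$ be the cuspidal cubic $y^2 = x^3$. After transforming the $h_i$ by an element of $\mathrm{GL}_3(k)$, we may assume:
\begin{enumerate}
\item $h_0(P) \neq 0$, and $1,x(P),y(P)$ are linearly independent over $\Qbb$.
\item $\pi$ is \'etale over the cusp, and the scheme $Z_0 := \pi^{-1}(C_0)$ is smooth elsewhere.
\end{enumerate}
Indeed, (1) holds on a coset of the Zariski dense subgroup $\mathrm{GL}_3(\Qbb)$, and (2) holds on a dense open set by Kleiman's transversality theorem. Shrink $X$ around $P$, keeping it affine, so that $x,y$ are regular. Let $\widetilde Z_0$ be the normalization of $Z_0$. Let $J_0 \subset \Cbb$ be a finite set of $j$-invariants which represents the elliptic isogeny factors of $\Jac(\widetilde Z_0)$. We call two complex numbers \emph{isogenous} if they are the $j$-invariants of isogenous elliptic curves.

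For $j \in \Cbb \smin \{0,1728\}$, put
\[ g_j(u) := u^3 + \alpha u + \beta, \qquad \alpha := -3j(j-1728), \quad \beta := -2j(j-1728)^2. \]
The elliptic curve $E_j : v^2 = g_j(u)$ has invariant $j$. For $m,n \in \Cbb^\times$, let $C_{j,m,n}$ be the plane cubic $ny^2 = g_j(mx)$. For fixed $j$, these cubics are pairwise distinct and isomorphic to $E_j$. Let $D_{j,m,n} \subset X_\Cbb$ be the divisor with the same equation.

\begin{proposition}\label{proposition:rare}
Fix $j$. Let $E$ range over the elliptic curves whose invariant is not isogenous to a member of $J_0 \cup \{j\}$. The number of $(m,n) \in \{1,\ldots,N\}^2$ for which $D_{j,m,n}$ involves $E$ is $o(N^2)$, uniformly in $E$.
\end{proposition}
\begin{proof}
Let $Y \subset \Gbb_m^2$ be the open set of those $a = (m,n)$ for which the scheme $Z_a := \pi^{-1}(C_{j,m,n})$ is smooth. These curves are ample on $S$, hence connected. Let $\Jcal \to Y$ be their relative Jacobian. By a factor we mean an isogeny factor.

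\emph{Step 1. The set $Y$ is nonempty, and $E$ is not a factor of every $\Jcal_a$.}
Take $a = (\epsilon^{-2},\epsilon^{-6})$. The cubic becomes
\begin{equation}\label{equation:cusp}
y^2 = x^3 + \alpha\epsilon^4x + \beta\epsilon^6,
\end{equation}
so we obtain a family of curves over the $\epsilon$-line with central fibre $Z_0$. By (2), it is smooth along $Z_0$ away from the points over the cusp. Near each of these points, its total space is locally isomorphic to~\eqref{equation:cusp}. In particular $a \in Y$ for small $\epsilon \neq 0$. Blowing up these points with weights $(2,3,1)$ for $(x,y,\epsilon)$ gives the usual semistable reduction of a cusp. The new central fibre is $\widetilde Z_0$ with a tail $E_j$ attached at each of these points. It is of compact type, so the Jacobians extend to an abelian scheme with central fibre $\Jac(\widetilde Z_0) \times E_j^{\deg\pi}$. If $E$ were a factor of every $\Jcal_a$, then, taking $\epsilon$ very general, it would be a factor of the geometric generic fibre. It would thus be a factor of the central fibre, which is excluded.

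\emph{Step 2. If $a = (m,n) \in Y$ and $D_{j,m,n}$ involves $E$, then $E$ is a factor of $\Jcal_a$.}
Let $\overline D \subset \overline X_\Cbb$ be the divisor given by the homogeneous cubic equation. It meets $S$ in the smooth scheme $Z_a$, so it is smooth along $Z_a$. Every component of $\overline D$ meets $S$, and $Z_a$ is connected, so $\overline D$ is irreducible. A nonconstant rational map from $\overline D$ to $E$ is regular on the smooth locus, hence along $Z_a$. If it were constant on $Z_a$, the closure of a general fibre would be a projective set of dimension $d-2$ disjoint from $S$. This is impossible, as $S$ is cut out by $d-2$ hyperplanes.

\emph{Step 3. Counting.}
Let $p_1,p_2 : Y \times Y \to Y$ be the projections, and apply Fact~\ref{fact:specialization} to $p_1^*\Jcal \times p_2^*\Jcal$. This gives a set of $o(N^4)$ exceptional pairs $(a,a')$, which does not depend on $E$. We claim that a pair of integral points of $Y$ is exceptional whenever $E$ is a factor of both $\Jcal_a$ and $\Jcal_{a'}$.

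Suppose not, and choose a homomorphism $\Jcal_a \to \Jcal_{a'}$ whose image is isogenous to $E$. A nonzero multiple of it extends to a homomorphism $p_1^*\Jcal \to p_2^*\Jcal$ over a connected finite \'etale cover $Y'$ of $Y \times Y$. The image is a family of elliptic curves over $Y'$. Along a fibre of either projection $Y' \to Y$, its members are factors of a fixed abelian variety. So their $j$-invariant takes countably many values there, and is locally constant along that fibre. It is therefore constant on $Y'$. Hence $E$ is a factor of every fibre of $\Jcal$, contradicting Step 1.

By the claim, the square of the number of $a \in Y \cap \{1,\ldots,N\}^2$ such that $E$ is a factor of $\Jcal_a$ is $o(N^4)$, uniformly in $E$. Only $O(N)$ of our points lie outside $Y$, so Step 2 concludes the proof.
\end{proof}

\subsection{Recovering constants from isogeny classes}

\begin{lemma}\label{lemma:constants}
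Let $A \subset \Cbb$ be a finitely generated $\Qbb$-algebra and let $J_0 \subset \Cbb$ be finite. There is a finite set $J \subset A \smin \{0,1728\}$ with the following property. If $s : A \to \Cbb$ is a ring homomorphism such that each $s(j)$, $j \in J$, is isogenous to a member of $J \cup J_0$, then $s$ is the inclusion.
\end{lemma}
\begin{proof}
Given finitely many complex numbers, for all large primes $p$ there is a valuation ring $\Ocal_p$ of $\Cbb$, of residue characteristic $p$, which contains them. Membership in $\Ocal_p$ is invariant under isogeny, because the modular polynomials $\Phi_n$ have integer coefficients and leading coefficient $\pm 1$ in each variable.

Suppose first that $A$ is a number field. Choose $p$ totally split in $A$, with $J_0 \subset \Ocal_p$. The valuation rings $s^{-1}(\Ocal_p)$, for the various embeddings $s$, are pairwise distinct. By approximation there is $j \in A \smin \{0,1728\}$ such that $j \in \Ocal_p$, but $s(j) \notin \Ocal_p$ for every $s$ other than the inclusion. Take $J := \{j\}$.

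Otherwise, write $A = \Qbb[a_1,\ldots,a_r]$ with every $a_i$ transcendental. Choose $3r$ distinct primes $p_{i,\nu}$, with $\nu = 1,2,3$, whose rings $\Ocal_{p_{i,\nu}}$ contain $J_0$ and $a_1,\ldots,a_r$. Let $J$ consist of the $a_i$ and the $a_i + 1/p_{i,\nu}$. The only member of $J \cup J_0$ outside $\Ocal_{p_{i,\nu}}$ is $a_i + 1/p_{i,\nu}$, and no member lies outside two of these rings.

Fix $i$, and put $a := a_i$ and $b := s(a)$. As $b$ is isogenous to a member of $J \cup J_0$, it lies in $\Ocal_p$ for at least two of the primes $p = p_{i,\nu}$. For these primes $b + 1/p \notin \Ocal_p$, so $b + 1/p$ must be isogenous to $a + 1/p$. Say $\Phi_n(a+1/p,\,b+1/p) = 0$, with $n$ depending on $p$. The extension $\Qbar(a,b)|\Qbar(a)$ is then that of the modular cover $X_0(n) \to X(1)$. It is unramified outside $a \in \{-1/p,\ 1728-1/p,\ \infty\}$. Using both primes, we see that it is unramified over $\Abb^1$, hence trivial. Thus $n = 1$ and $b = a$.
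\end{proof}

\section{Proof of the main theorems}\label{section:proof}

Here is the precise form of Theorem~\ref{main:A}.

\begin{theorem}\label{theorem:main}
Let $X$ be a smooth $k$-variety of dimension $d \geq 2$. Every point of $X$ has a basis of affine open neighbourhoods $U$ with the following property. Let $V$ be a smooth complex variety of dimension $d$ such that $\HH^*(U,\Cbb) \cong \HH^*(V,\Cbb)$ as graded $\Cbb$-algebras.
\begin{enumerate}
\item If $\Gr_3\HH^2(U,\Qbb) \cong \Gr_3\HH^2(V,\Qbb)$ as Hodge structures, then $V \cong U_\Cbb$ over $\Cbb$.
\item If $k = \Qbar$, then $V \cong U \otimes_{k,s} \Cbb$ for some embedding $s : k \to \Cbb$.
\end{enumerate}
\end{theorem}

Conversely, all the varieties $U \otimes_{k,s} \Cbb$ have isomorphic complex cohomology algebras, by comparison with $\ell$-adic cohomology.

\subsection{Choosing the neighbourhood}

Since $X$ may be replaced by any open subset, it suffices to find one such $U$ around a given closed point $P$. Shrink $X$, and choose $x,y$ and $J_0$, as in \S\ref{subsection:family}. Embed $X$ as a closed subvariety of $\Abb^r$, with coordinates $z_1 = x$, $z_2 = y$, $z_3,\ldots,z_r$. Let $A \subset k$ be a finitely generated $\Qbb$-algebra containing the coefficients of a set of generators of the ideal of $X$. Let $J \subset A$ be given by Lemma~\ref{lemma:constants}.

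The subring $A[z] \subset \Ocal(X)$ is generated over $\Qbb$ by a finite frame $t$ at $P$ with $t_1 = x$ and $t_2 = y$. Indeed, for any further generator $g$, the element $g + my$ satisfies the two conditions on a frame for all but at most two integers $m$. We fix polynomials in $\Qbb[T]$ representing the $z_i$, the members of $J$, and a finite set of nonzero generators of $A$, and we denote them by the same letters.

By Proposition~\ref{proposition:accessible}, there is a construction $\Sigma_0$ which contains:
\begin{itemize}
\item all $T_i$ and $T_i - 1$, and $T_1 - T_i$ for $i \neq 1$;
\item $T_1 + R$ and $T_1 + R - 1$, for $R$ in a finite generating set of $\ker(\Qbb[T] \to A[z])$;
\item the chosen generators of $A$, and $j$ and $j - 1728$ for $j \in J$.
\end{itemize}
Let $N$ be a large integer, and put $M := \lfloor N^{2-1/d} \rfloor \geq N$. All bounds and implied constants below are independent of $N$. By Proposition~\ref{proposition:cost}, there are a fixed $m_0$ and a construction $\Sigma_1 \supset \Sigma_0$, with $O(M)$ members of bounded degree, which contains:
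\begin{itemize}
\item $z_i - m$, for all $i$ and $m_0 \leq m \leq m_0 + M$;
\item $mT_2^2$, $mT_2^2 - 1$, $-g_j(mT_1)$ and $1 - g_j(mT_1)$, for $j \in J$ and $m_0 \leq m \leq N$.
\end{itemize}
Finally, let $\Sigma$ be obtained from $\Sigma_1$ by adding those polynomials
\[ H_{j,m,n} := nT_2^2 - g_j(mT_1) = (nT_2^2 - 1) + (1 - g_j(mT_1)), \qquad j \in J, \quad m_0 \leq m,n \leq N, \]
which do not vanish at $P$. For each $j$, this retains $N^2 - O(N)$ pairs $(m,n)$. The displayed equality is an instance of rule (c), because the two quotients in that rule generate $k(y^2,g_j(mx))$. So $\Sigma$ is a construction.

Let $U \subset X$ be the open set on which all $H(t)$, $H \in \Sigma$, are invertible. It is an affine neighbourhood of $P$. We fix $N$ so large that the following two conditions hold.
\begin{enumerate}
\item[(i)] Proposition~\ref{proposition:betti} applies to $U \otimes_{k,s} \Cbb$ for every embedding $s : k \to \Cbb$.
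\item[(ii)] For each $j \in J$, more than $N^2/2$ pairs $(m,n)$ were retained. On the other hand, $\mu(U_\Cbb,E) < N^2/2$ for every elliptic curve $E$ whose invariant is not isogenous to a member of $J \cup J_0$.
\end{enumerate}
For (i), we have removed $Q = O(N^2)$ hypersurfaces of bounded degree, and each coordinate omits $M$ integers. Now $Q^{d-2} = O(N^{2d-4})$, while $(M-1)^{d-1} \sim N^{2d-3+1/d}$. For (ii), Lemma~\ref{lemma:multiplicity}(1) and Proposition~\ref{proposition:rare} give $\mu(U_\Cbb,E) \leq O(M) + o(N^2) = o(N^2)$, uniformly in $E$.

\subsection{Concluding the proof of Theorem~\ref{theorem:main}}

Let $\phi : \HH^*(U,\Cbb) \cong \HH^*(V,\Cbb)$ be an isomorphism of graded algebras, and put $L := \Cbb(V)$. By Proposition~\ref{proposition:standard}, the pentagons $\phi\pbf(x,t_i)$, $i \neq 1$, are standard. They share their first two entries. By~\eqref{equation:ratio}, there are therefore a single $\lambda \in \Cbb^\times$ and functions $\tau_i \in L$ with
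\[ \lambda \cdot \phi\pbf(x,t_i) = \pbf(\tau_1,\tau_i) \qquad (i \neq 1). \]
The map $\chi := \lambda \cdot \phi\kappa : \Ocal(U)^\times/k^\times \to \HH^1(L)$ is admissible. The first condition follows from~\eqref{equation:steinberg}. In the second, the product is a nonzero element of $\Frm^2\HH^2(V,\Cbb)$, and this space injects into $\HH^2(L)$.

By Proposition~\ref{proposition:transport}, the assignment $t_i \mapsto \tau_i$ defines a ring homomorphism $\rho : A[z] \to L$, and
\begin{equation}\label{equation:rho}
\rho(H(t)) \neq 0, \qquad \kappa(\rho(H(t))) = \lambda \cdot \phi\kappa(H(t)) \qquad (H \in \Sigma).
\end{equation}
These classes lie in $\HH^1(V,\Cbb)$, so each $\rho(H(t))$ is a unit on $V$. In particular $\rho$ takes values in $\Ocal(V)$. Applied to the generators of $A$, equation~\eqref{equation:rho} shows that $\rho$ restricts to a homomorphism $s : A \to \Cbb$. It also shows that $s(j) \neq 0,1728$ for $j \in J$.

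Assume the hypothesis of (1), and let $j \in J$. The morphism $(\tau_1,\tau_2) : V \to \Abb^2$ is dominant. Its image avoids more than $N^2/2$ of the cubics $C_{s(j),m,n}$, because the corresponding $\rho(H_{j,m,n}(t))$ are units. Lemmas~\ref{lemma:kernel} and~\ref{lemma:multiplicity}(2) give
\[ \mu(U_\Cbb,E_{s(j)}) = \mu(V,E_{s(j)}) > N^2/2. \]
By (ii), $s(j)$ is isogenous to a member of $J \cup J_0$. Lemma~\ref{lemma:constants} shows that $s$ is the inclusion, and we extend it to the inclusion $s : k \to \Cbb$. Under the hypothesis of (2), $A$ is a number field, and we extend $s$ to an embedding $s : k \to \Cbb$ in any way.

In both cases, the functions $\rho(z_i)$ satisfy the equations of $X \otimes_{k,s} \Cbb$. Since the $\rho(H(t))$ are units, they define a morphism
\[ f : V \to U \otimes_{k,s} \Cbb. \]
Choose $d$ independent functions among the $z_i - m_0$. The product of their Kummer classes is nonzero. By~\eqref{equation:rho}, the same holds for their images under $\rho$, so $f$ is dominant. Its source and target have the same Betti numbers, so $f$ is an isomorphism by (i). \qed

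\medskip

The proof uses only a part of the algebra $\HH^*(U,\Cbb)$: the Betti numbers, the space $\HH^1(U,\Cbb)$, and the knowledge of which products of two or of $d$ classes of degree one vanish.

\subsection{Proof of Theorem~\ref{main:B}}

Let $L'$ be the fraction field of $L \otimes_l \Cbb$. We first check that $\HH^n(L|l,\Lambda) \to \HH^n(L')$ is injective for $n \leq 2$; the same then holds for $K|k$. Since $\Lambda$ is flat over $\Zbb$, it suffices to treat $\HH^n(L|l,\Zbb) \to \HH^n(L'|\Cbb,\Qbb)$, and only $n = 2$ needs an argument. Torsion classes of degree two are Chern classes of line bundles, so they vanish generically. Hence an integral class on a smooth $l$-model which dies in $\HH^2(L'|\Cbb,\Qbb)$ is the class of a complex divisor. That divisor is algebraically equivalent to one defined over $l$, so the class dies in $\HH^2(L|l,\Zbb)$.

Put $\chi := \phi\kappa : K^\times/k^\times \to \HH^1(L')$. Then $\chi(u) \cup \chi(v) \neq 0$ exactly when $u,v$ are independent. So every nonzero multiple of $\chi$ is admissible. By Lemma~\ref{lemma:forms}(2), a nonzero class in $\HH^1(K|k,\Lambda)$ has nonzero product with some other class. Hence $\phi$ is injective, and so is its extension of scalars to $\Cbb$, which we also call $\phi$. Let $\Kcal$ be the complex span of $\kappa(K^\times)$. The space
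\[ \Ncal := \{ \alpha \in \Kcal \mid (\phi\alpha)^{1,1} = 0 \} \]
embeds in $I^{1,0} \oplus I^{0,1}$, so it has finite dimension.

\emph{Step 1. If $u,v$ are independent and $\kappa(u),\kappa(v) \notin \Ncal$, then $\chi(u)^{1,1} \cup \chi(v)^{1,1} \neq 0$.}
We use the argument of Castelnuovo and de Franchis. The classes $\chi(u-m)$, $m \in \Zbb$, span a space of infinite dimension on which all products vanish. This space contains linearly independent elements $\beta,\beta'$ of $I^{1,1}$. Then $h := \beta'/\beta$ is a nonconstant function with $dh \wedge \beta = 0$. Let $L_u$ be the algebraic closure of $\Cbb(h)$ in $L'$. A closed form $w\,dh$ has $w \in L_u$. If it is logarithmic, then it has only simple poles on the curve of $L_u$, since a higher pole pulls back to a higher pole. Thus every logarithmic form proportional to $dh$ comes from $\HH^1(L_u)$.

This applies to $\beta$, so $\overline\beta$ is also a nonzero form from $L_u$. Apply Lemma~\ref{lemma:forms}(1) to $\chi(u) \cup \beta = 0$ and to its conjugate. We find that $\chi(u)^{1,1}$, $\chi(u)^{1,0}$ and the conjugate of $\chi(u)^{0,1}$ are proportional to $dh$. Hence $\chi(u)$ comes from $\HH^1(L_u)$. Define $L_v$ in the same way. Since $\HH^2(L_u) = 0$ and $\chi(u) \cup \chi(v) \neq 0$, we have $L_u \neq L_v$. Nonzero forms from these two fields therefore have nonzero wedge product.

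\emph{Step 2. A frame at the generic point.}
Choose a smooth model $U$ of $K|k$ with $\Ncal \subset \HH^1(U,\Cbb)$, and a nonconstant $x \in K$. After adding an integer to $x$, both $x$ and $x-1$ have zeros on $U$. Residues show that $\kappa(x)$ and $\kappa(x-1)$ are linearly independent modulo $\Ncal$. Given $g \in K$ independent of $x$, shrink $U$ so that $x(x-1)$ is a unit and $(x,g) : U \to \Abb^2$ is a smooth morphism. For almost all integers $m$, the zero loci in $U$ of $g+m$, $g+m-1$ and $x-g-m$ are nonempty and pairwise without common components. So the entries of $\pbf(x,g+m)$ are linearly independent modulo $\Ncal$. By Step 1, $\phi\pbf(x,g+m)$ is nondegenerate.

Choose such an $m$ for each $g$. Together with $t_1 := x$, the elements $g+m$ form a frame $t$ at the generic point. We have $\Qbb[t] = K$, since every element of $K$ is a difference of two elements independent of $x$.

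\emph{Step 3. The embedding.}
By Lemma~\ref{lemma:nondegenerate} and~\eqref{equation:ratio}, there are $\lambda \in \Cbb^\times$ and $\tau_i \in L'$ with $\lambda \cdot \phi\pbf(x,t_i) = \pbf(\tau_1,\tau_i)$ for $i \neq 1$. Propositions~\ref{proposition:accessible} and~\ref{proposition:transport}, with $\Theta = K^\times$, give an embedding $\rho : K \to L'$ such that $\lambda\chi(g) = \kappa(\rho g)$ for all $g \in K^\times$. In particular $\rho^{-1}(\Cbb) = k$.

Let $g \in K \smin k$. The functions $\rho g$ and $\rho g - 1$ are units on the complexification of some smooth $l$-model of $L$. Hence $\rho g = ch$ and $\rho g - 1 = c'h'$, with $h,h' \in L^\times$ and $c,c' \in \Cbb^\times$. Now $ch - c'h' = 1$, and $h,h'$ are linearly independent over $\Cbb$. As $L$ and $\Cbb$ are linearly disjoint over $l$, we get $c \in l$. Thus $\rho(K) \subset L$.

Uniqueness of $\rho$ and $\lambda$ follows from~\eqref{equation:ratio}, applied to $\chi(g)$ and $\chi(g-1)$. If $\phi$ is bijective, then $\phi^{-1}$ also satisfies the hypotheses of the theorem. By uniqueness, its embedding is inverse to $\rho$. \qed

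\appendix
\section{The case of curves}

In view of Theorem~\ref{main:A}, it remains to prove Theorem~\ref{main:C} for curves. Let $C$ be a smooth projective complex curve of genus $g$, with Jacobian $J$. For a nonempty finite set $S \subset C$, let $\Gamma_S \subset J(\Cbb) \otimes \Qbb$ be the span of the differences of points of $S$. The mixed Hodge structure $\HH^1(C \smin S,\Qbb(1))$ is the realization of the $1$-motive $[\Div^0_S(C) \to J]$. By~\cite[\S10]{HodgeIII}, to give it up to isomorphism is the same as to give the number $|S|$ and the pair $(J,\Gamma_S)$ up to isogeny.

If $g = 0$ and $|S| \geq 4$, then moving $S$ changes the curve but not these data. If $g = 1$ and $|S| \geq 2$, then translating one point of $S$ by torsion points gives infinitely many isomorphism classes with the same data. Since $\HH^2$ vanishes for affine curves, no sufficiently small open subset is a Torelli variety in these cases. The following theorem settles the remaining ones. Its use of derivations is in the spirit of Buium~\cite{Buium}.

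\begin{theorem}
Assume $g \geq 2$. Every finite set $S_0 \subset C$ is contained in a finite set $S$ such that any smooth complex curve $V$ with $\HH^1(V,\Qbb) \cong \HH^1(C \smin S,\Qbb)$, as mixed Hodge structures, is isomorphic to $C \smin S$.
\end{theorem}
\begin{proof}
Enlarge $S_0$ so that $|S_0| > 2g+2$, and fix $o \in S_0$. Let $k_0 \subset \Cbb$ be a countable algebraically closed field over which $C$ and the points of $S_0$ are defined. Choose $P \in C(\Cbb) \smin C(k_0)$, and put
\[ \Gamma := \Gamma_{S_0 \cup \{P\}}, \qquad S := \{ Q \in C(\Cbb) \mid Q - o \in \Gamma \}. \]
By the Mordell--Lang theorem~\cite{McQuillan}, $C$ meets every subgroup of finite rank of $J(\Cbb)$ in a finite set. So $S$ is finite, and $\Gamma_S = \Gamma$.

Write $V = C' \smin S'$, with $C'$ smooth and projective, and let $J'$ be the Jacobian of $C'$. Then $|S'| = |S|$, and there is an isogeny $u : J' \to J$ with $u\Gamma_{S'} = \Gamma$. The variety $J'$, its principal polarization and $u$ descend to $k_0$. By the classical Torelli theorem, so does $C'$. For any fixed $Q_0 \in S'$, there are rational numbers $r_Q$, not all zero, with
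\begin{equation}\label{equation:congruence}
u(Q - Q_0) \equiv r_Q \cdot (P - o) \pmod{J(k_0) \otimes \Qbb} \qquad (Q \in S').
\end{equation}

We claim that $S'$ contains a $k_0$-point. Otherwise, choose a $k_0$-derivation $\partial$ of $\Cbb$ which is nonzero on $k_0(P)$ and on each $k_0(Q)$, $Q \in S'$. It defines a nonzero tangent vector at each of these points. Evaluating regular $1$-forms on it gives $\dot P \in \Lie J$ and $\dot Q \in \Lie J'$. The logarithmic derivative $J(\Cbb) \to \Lie J$ is a homomorphism which kills $J(k_0)$, so~\eqref{equation:congruence} gives
\[ \dot Q = \dot Q_0 + r_Q\,w, \qquad w := u^{-1}\dot P. \]
If $g \geq 3$, some nonzero $1$-form on $C'$ kills both $\dot Q_0$ and $w$. It vanishes at every point of $S'$, so $|S'| \leq 2g-2$, a contradiction.

If $g = 2$, write $C'$ as $y^2 = F(1,x)$, with $F$ a binary sextic form over $k_0$. In the coordinates given by $dx/y$ and $x\,dx/y$, we have $\dot Q = (a,b) = (\partial x/y,\ x\,\partial x/y)$. This vector determines $Q$, and it satisfies
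\[ (a\,\partial b - b\,\partial a)^2 = F(a,b). \]
Substitute $(a,b) = \dot Q_0 + rw$ with $r \in \Qbb$. The left side has degree at most $4$ in $r$. On the right, the coefficient of $r^6$ is $F(w)$. This is nonzero: the direction of $\dot P$ is the canonical image of $P$, which is not a $k_0$-point. So there are at most six values of $r$, and $|S'| \leq 6$. This contradiction proves the claim.

Now take $Q_0 \in S' \cap C'(k_0)$, and choose $Q \in S'$ with $r_Q \neq 0$. There are nonzero integers $m,n$ and a point $\gamma \in J(k_0)$ with
\[ m \cdot u(Q - Q_0) = n \cdot (P - o) + \gamma. \]
The two sides are the values, at the generic points $Q$ and $P$, of $k_0$-morphisms $C' \to J$ and $C \to J$. These morphisms therefore have the same image. That image generates $J$, so its normalization has genus at least $g$. By the Riemann--Hurwitz formula, both morphisms are birational onto it. We obtain an isomorphism $h : C' \to C$ with $h(Q) = P$ and $n\,h_* = m\,u$. Then $\Gamma_{h(S')} = \Gamma$ and $P \in h(S')$, so $h(S') \subset S$. These sets have the same size, hence $h$ restricts to an isomorphism $V \cong C \smin S$.
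\end{proof}

\end{document}
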